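\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tf}{\mathtt F}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\sk}{\mathsf k}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\renewcommand{\hat}{\widehat}
\renewcommand{\tilde}{\widetilde}

\begin{document}

\title[Exact asymptotics for the polymer in dimension $1+2$]{Exact high-temperature asymptotics for the directed polymer in dimension $1+2$}
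\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the gap $\Delta\tf(\beta)$ between the annealed and quenched free energies of the directed polymer in dimension $1+2$. We prove that, as $\beta\to0$,
\[
\Delta\tf(\beta)=\fc\,e^{-\pi/\sigma^2(\beta)}\big(1+O(e^{-c/\beta^2})\big),
\]
where $\sigma^2(\beta)$ is the variance of the normalized Boltzmann weight and $\fc>0$ does not depend on the law of the environment. The analogous statement holds for the Lyapunov exponent of every positive moment. This settles two conjectures of Berger and Nakajima. Up to an explicit factor, $\fc$ is the decay rate of the critical two-dimensional stochastic heat flow.
\end{abstract}

\maketitle

\section{Introduction}

The directed polymer, which goes back to Huse and Henley \cite{HH}, is a random walk on $\Z^d$ reweighted by a random space-time potential. Its behavior at high temperature is decided by the dimension.

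In dimension $1+3$ and above, the polymer is diffusive when the disorder is weak \cite{B,CY}. In dimension $1+1$, it is localized at all temperatures \cite{CH,CSY,CV}, and the exact asymptotics of the free energy were found by Nakashima \cite{N19}.

Dimension $1+2$ is the marginal case. Localization still holds at all temperatures \cite{L}, but it only sets in on a length scale which is exponentially large in the square of the temperature. So far, the free energy was known up to multiplicative constants. We show that it has an exact, universal asymptotic form, with an exponentially small relative error.

\subsection{Directed polymer in random environment}

Let $S$ be the simple random walk on $\Z^2$ started at the origin, with law $\bP$. Let $(\omega_{t,x})$ be i.i.d.\ random variables with law $\P$. We assume only that
\begin{equation}\label{hyp}
\E[\omega]=0,\qquad \E[\omega^2]=1,\qquad \lambda(\beta):=\log\E[e^{\beta\omega}]<\infty\ \text{ for $|\beta|$ small.}
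\end{equation}
The normalized weights, their variance, and the normalized partition function are
\[
\xi_{t,x}:=e^{\beta\omega_{t,x}-\lambda(\beta)},\qquad
\sigma^2=\sigma^2(\beta):=e^{\lambda(2\beta)-2\lambda(\beta)}-1,\qquad
\hat Z_n:=\bE\Big[\prod_{t=1}^n\xi_{t,S_t}\Big].
\]
The gap between the annealed and quenched free energies, and the Lyapunov exponent of order $p>0$, are defined by
\[
\Delta\tf(\beta):=-\lim_{n\to\infty}\frac1n\E[\log\hat Z_n],\qquad
\tf_p(\beta):=\lim_{n\to\infty}\frac1n\log\E[\hat Z_n^p].
\]
Both limits exist by super- or subadditivity, see \cite[Prop.~2.5]{CSY} and Section~\ref{sec:fv}. The gap is positive exactly when the endpoint of the polymer localizes \cite{CH,CSY}.

\subsection{Main results}

Improving on \cite{L,N14}, Berger and Lacoin \cite{BL} proved that $\beta^2\log\Delta\tf(\beta)\to-\pi$. Berger, Caravenna and Turchi \cite{BCT} then obtained the lower bound, and Berger and Nakajima \cite{BN} the upper bound, in
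\[
c\,e^{-\pi/\sigma^2}\le\Delta\tf(\beta)\le C\,e^{-\pi/\sigma^2}.
\]
In \cite[Conjectures 1 and 2]{BN} it is conjectured that $e^{\pi/\sigma^2}\Delta\tf(\beta)$ and $e^{\pi/\sigma^2}\tf_p(\beta)$ converge. We prove both conjectures, with a rate.

\begin{theorem}\label{thm:main}
There is a universal constant $\fc\in(0,\infty)$ such that, for every environment satisfying \eqref{hyp}, there exists $c>0$ for which
\[
\Delta\tf(\beta)=\fc\,e^{-\pi/\sigma^2(\beta)}\big(1+O(e^{-c/\beta^2})\big)\qquad\text{as }\beta\downarrow0.
\]
\end{theorem}

This determines $\log\Delta\tf(\beta)$ to all orders in $\beta$. For instance, if $\kappa_3,\kappa_4$ are the third and fourth cumulants of $\omega$, then
\[
\Delta\tf(\beta)\sim\fc\,\exp\Big(-\frac{\pi}{\beta^2}+\frac{\pi\kappa_3}{\beta}+\pi\Big(\frac12+\frac{7\kappa_4}{12}-\kappa_3^2\Big)\Big).
\]

\begin{theorem}\label{thm:moments}
There are universal constants $\fc_p$, negative for $p\in(0,1)$ and positive for $p>1$, such that for every environment satisfying \eqref{hyp}, there exists $c>0$ for which, for each $p\in(0,\infty)\setminus\{1\}$,
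\[
\tf_p(\beta)=\fc_p\,e^{-\pi/\sigma^2(\beta)}\big(1+O(e^{-c/\beta^2})\big)\qquad\text{as }\beta\downarrow0.
\]
\end{theorem}

The constant $\fc$ has a meaning in the continuum. Let $\alpha:=\gamma_{\rm E}+\log16-\pi$, where $\gamma_{\rm E}$ is Euler's constant, and fix $\vartheta\in\R$. Let $n\to\infty$ along even integers and $\beta\to0$ in the critical window
\begin{equation}\label{window}
n\,e^{-\pi/\sigma^2(\beta)}\longrightarrow e^{\vartheta-\alpha}.
\end{equation}
Consider the normalized partition function of length $\lfloor tn\rfloor$, with a starting point distributed as $S_n$. By the theorem of Caravenna, Sun and Zygouras \cite[Thm.~1.1]{CSZ23}, in the form recalled in \cite[\S2.1]{BCT}, it converges in law to $\mathscr Z^\vartheta_t(\varphi)$. This is the mass at time $t$ of the critical stochastic heat flow started from the density $\varphi(x)=\pi^{-1}e^{-|x|^2}$. The mass is known to decay exponentially in $t$ \cite{BCT}. We identify the rate.

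\begin{theorem}\label{thm:shf}
There exists $c>0$ such that, for every $\vartheta\in\R$ and all sufficiently large $t$,
\[
\P\Big(\big|\log\mathscr Z^\vartheta_t(\varphi)+\fc\,e^{\vartheta-\alpha}\,t\big|\ge t^{1-c}\Big)\le e^{-t^{1/5}}.
\]
\end{theorem}

\subsection{Strategy of the proof and organization of the paper}

Let $N=e^{\pi/\sigma^2}$ be the correlation length. We do not pass to the continuum limit. Instead we compare two lattice polymers with correlation lengths of the same order, and show that the corresponding values of $N\Delta\tf$ differ by at most a negative power of $N$. Summing over dyadic scales gives the convergence and its rate. The comparison has three steps.

\begin{itemize}
\item[(i)] We cut both systems into time slabs whose length is a power of $N$ slightly smaller than one, and rescale them to fit the same space-time. The slab lengths are tuned so that the first system is slightly more disordered than the second.
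\item[(ii)] We exchange the slabs one at a time. To second order, the effect of an exchange has a definite sign and is proportional to the overlap of two replicas in the slab. The remainder involves a higher power of this overlap.
\item[(iii)] We show that the overlap is small, whatever happens far from the slab, by averaging over a time window much longer than a slab and much shorter than $N$. The second-order term then absorbs the remainder.
\end{itemize}
All the moment estimates are thus needed only at subcritical lengths. The stochastic heat flow is not used in the proofs of Theorems \ref{thm:main} and \ref{thm:moments}.

Lindeberg-type replacements underlie the construction of the stochastic heat flow in \cite{CSZ23} and its characterization by Tsai \cite{T}, who exchanges time slabs. Those results concern a fixed multiple of $N$ and give no rate. Paying for an error by a small change of a parameter is in the spirit of \cite{AG}. The use of hypercontractivity with an exponent close to $2$ is borrowed from \cite{CSZ20}.

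In Section~\ref{sec:renorm} we state the comparison and deduce the three theorems. The comparison is proved in Section~\ref{sec:key}. Section~\ref{sec:conc} contains a concentration inequality and the finite-volume estimates.

\subsection{What remains open?}

We do not compute $\fc$. It is known that $\fc_2=16e^{-\pi}$ \cite[Thm.~1.3]{BN}. For a Gaussian environment, Liu and Xie \cite{LX} proved that $\E\log\hat Z_n\ge-\frac12\log\E[\hat Z_n^2]$, so that $\fc\le8e^{-\pi}$. The exponent $c$ that we obtain is very small, and we do not determine its optimal value. The expansion of $\tf_2$ in \cite[Thm.~1.3]{BN} shows that the form of the error in Theorem~\ref{thm:moments} cannot be improved in general.

\subsection{Some notations}

Throughout, $\beta$ is small and
\[
N:=e^{\pi/\sigma^2},\qquad \delta:=10^{-4},\qquad \tilde\sigma^2:=(1+\delta/4)\sigma^2 .
\]
Since $\sigma^2$ is continuous and increasing, we may use $N$ as the parameter in place of $\beta$. The constants $c,C$, and the threshold on $\beta$, may depend on the law of the environment and on the order of the moments considered. For $0\le a<b$ and $\theta\ne0$ we set
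\[
\hat Z_{a,b}:=\bE\Big[\prod_{a<t\le b}\xi_{t,S_t}\Big],\qquad \psi_{a,b}(\theta):=\frac1\theta\log\E\big[\hat Z_{a,b}^{\theta}\big].
\]
For two walks we write $L_n:=\sum_{t=1}^n\ind_{\{S_t=S'_t\}}$.

To avoid parity issues we replace $S_t=(x_1,x_2)$ by $\frac12(t+x_1+x_2,\,t+x_1-x_2)$. Thus, from now on, \emph{the increments of $S$ are uniform on $\{0,1\}^2$}. This does not change the law of the partition functions. Let $g_t(x):=(2\pi t)^{-1}e^{-|x|^2/2t}$. With $x=(2z-(n,n))/\sqrt n$, Stirling's formula and Hoeffding's inequality give
\begin{equation}\label{llt}
\begin{gathered}
\bP(S_n=z)=\frac4n\,g_1(x)\Big(1+O\Big(\frac{1+|x|^4}{n}\Big)\Big)\quad\text{if }|x|\le n^{1/6},\\
\bP\big(|2S_n-(n,n)|\ge s\sqrt n\big)\le4e^{-s^2/4}.
\end{gathered}
\end{equation}
Finally, let $\bar p_t(z):=\bP^{\otimes2}(S_t-S'_t=z)=\bP(S_{2t}=z+(t,t))$. Since $\bar p_t(0)=\frac1{\pi t}+O(t^{-2})$, we have
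\begin{equation}\label{Rn}
R_n:=\sum_{t=1}^n\bar p_t(0)=\frac{\log n+\alpha}{\pi}+O(1/n).
\end{equation}
The value of $\alpha$, recalled in \cite[\S2.1]{BCT}, is used only to match \eqref{window} with the usual parametrization.

\section{Renormalization}\label{sec:renorm}

\subsection{Comparison of two polymers}

Consider two polymer models $A$ and $B$, each with its own environment law satisfying \eqref{hyp} and its own temperature. Let $N_A,N_B$ be their correlation lengths, and write $N=N_A$. We take integers $m_A,m_B,K_0,K$ such that
\begin{equation}\label{param}
\frac{N_B}{N},\ \frac{m_A}{N^{1-3\delta}},\ \frac{m_B}{N^{1-3\delta}}\in\Big[\frac18,8\Big],\qquad 2N^\delta\le K_0<K\le N^{6\delta},
\end{equation}
and we set
\[
\Lambda:=\log\frac{m_A/N_A}{m_B/N_B},\qquad \psi^\star(\theta):=\psi^\star_{K_0m_\star,Km_\star}(\theta),\quad\star\in\{A,B\}.
\]
When $\Lambda>0$, a slab of length $m_A$ in model $A$ is more disordered than a slab of length $m_B$ in model $B$.

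\begin{proposition}\label{prop:key}
There exists $\eta\in(0,\delta/8]$, depending only on the two environment laws, with the following property. For every $\bar\theta\ge1$ and all large $N$, if \eqref{param} holds and $\Lambda\ge N^{-\eta}$, then for $0<|\theta|\le\bar\theta$,
\[
\psi^A(\theta)\le\psi^B(\theta)+N^{-\delta}\ \text{ if }\theta\le1,\qquad
\psi^A(\theta)\ge\psi^B(\theta)-N^{-\delta}\ \text{ if }\theta\ge1.
\]
\end{proposition}

The next result, proved in Section~\ref{sec:fv}, relates finite systems to the infinite one.

\begin{proposition}\label{prop:fv}
Let $0\le a<b$ and $n=b-a$. For every $p>0$,
\begin{equation}\label{fv1}
|p\,\psi_{a,b}(p)-n\tf_p|\le4|p-1|\log(b+1).
\end{equation}
Moreover there exists $\theta_0>0$ such that, for $0<\theta\le\theta_0$,
\begin{equation}\label{fv2}
|\psi_{a,b}(\pm\theta)+n\Delta\tf|\le C\theta\Big(1+\frac{n}{N^{1-\delta}}\Big)+\frac{C}{\theta}\log(b+1).
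\end{equation}
\end{proposition}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:moments}}

Let $f$ denote either $N\Delta\tf$, or $N|\tf_p|$ for a fixed $p\neq1$. Take two models with $N_B/N_A\in[\frac12,2]$, and choose
\[
K_0=\lceil N^{5\delta}\rceil,\quad K=2K_0,\quad m_B=\lfloor N^{1-3\delta}\rfloor,\quad m_A=\big\lceil m_B\,e^{N^{-\eta}}N_A/N_B\big\rceil .
\]
Then $N^{-\eta}\le\Lambda\le2N^{-\eta}$, and $n_\star:=K_0m_\star$ is of order $N^{1+2\delta}$. We apply Proposition~\ref{prop:key} with $\theta=N^{-3\delta/2}$ in the first case and with $\theta=p$ in the second, and we use Proposition~\ref{prop:fv} on both sides. Since $\tf_p$ has the sign of $p-1$, we obtain in all cases
\[
\frac{n_B}{N_B}f_B\le\frac{n_A}{N_A}f_A+CN^{3\delta/2}\log N .
\]
Dividing by $n_B/N_B\ge cN^{2\delta}$ gives $f_B\le e^{\Lambda}f_A+N^{-\delta/3}$. The roles of $A$ and $B$ can be exchanged, and therefore
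\begin{equation}\label{cauchy}
|\log(1+f_A)-\log(1+f_B)|\le CN^{-\eta}.
\end{equation}
Take first the same environment law in both models. Summing \eqref{cauchy} over dyadic scales shows that $f$ has a finite limit $f_\infty$, and that
\begin{equation}\label{rate}
f=f_\infty+O(N^{-\eta}).
\end{equation}
Take next two different laws and $N_A=N_B$. Then \eqref{cauchy} shows that $f_\infty$ does not depend on the law. This defines $\fc:=\lim N\Delta\tf$ and $\fc_p:=\lim N\tf_p$.

It remains to check that the limits are not zero. By \cite[Prop.~2.1]{BL}, for every $\varepsilon>0$ and $\beta$ small enough, we have $\E[\hat Z_{j\ell}^{1/2}]\le2^{-j}$ for all $j\geq1$, where $\ell$ is an integer of order $e^{(1+2\varepsilon)\pi/\beta^2}$. As $\sigma^2\sim\beta^2$, this means that $|\tf_{1/2}|\ge N^{-1-o(1)}$. In view of \eqref{rate}, this forces $\fc_{1/2}<0$. The function $p\mapsto\fc_p$ is convex, non-positive on $(0,1)$, and vanishes at $1$. Hence it is negative on $(0,1)$ and positive on $(1,\infty)$. Finally, $\fc\ge-2\fc_{1/2}>0$ by Jensen's inequality. \qed

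\subsection{Proof of Theorem \ref{thm:shf}}

Fix one environment law and set $\varrho:=e^{\vartheta-\alpha}$. Consider the two sequences of correlation lengths
\[
N_j^\pm:=\varrho^{-1}\,2^j\exp\big(\pm2^{-j\eta/2}\big).
\]
Both satisfy \eqref{window} with $n=2^j$. For $t$ large, let $\theta:=t^{-3/4}$, $T^+:=\lfloor t\rfloor$ and $T^-:=\lceil t\rceil$, and choose $j_0$ such that $2^{2\delta j_0}\in[t,2t]$. Let $\psi_j^\pm$ be the value of $\psi_{2^j,(1+T^\pm)2^j}(\pm\theta)$ for the model with correlation length $N_j^\pm$.

For $j\ge j_0$, choose $i$ such that $2^{j-i}/(N_j^\pm)^{1-3\delta}\in[\frac12,1]$. We compare levels $j$ and $j+1$ using the slab lengths $2^{j-i}$ and $2^{j+1-i}$, with $K_0=2^i$ and $K=(1+T^\pm)2^i$. Then \eqref{param} holds. Let $A$ be level $j+1$ for the sign $+$, and level $j$ for the sign $-$. In both cases $\Lambda=2^{-j\eta/2}(1-2^{-\eta/2})\ge N^{-\eta}$. Summing the errors in Proposition~\ref{prop:key}, we get
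\[
\psi_j^+\le\psi^+_{j_0}+C,\qquad \psi_j^-\ge\psi^-_{j_0}-C\qquad\text{for all }j\ge j_0 .
\]
At level $j_0$ we have $N^{2\delta}\asymp t$. Hence \eqref{fv2} and \eqref{rate} give $\psi^\pm_{j_0}=-\fc\varrho t+O(t^{1-2c})$, with $c:=\eta/(8\delta)\le1/64$.

Since $(\hat Z_{a,b})_{b>a}$ is a martingale, $\E[\hat Z_{a,b}^{\theta}]$ is non-increasing in $b$ and $\E[\hat Z_{a,b}^{-\theta}]$ is non-decreasing in $b$. Letting $j\to\infty$ and using Fatou's lemma, we obtain
\[
\E\big[\mathscr Z_t^\vartheta(\varphi)^{\pm\theta}\big]\le\exp\big(\mp\theta\fc\varrho t+C\theta t^{1-2c}\big).
\]
Markov's inequality concludes the proof. \qed

\section{Proof of the key Proposition \ref{prop:key}}\label{sec:key}

In this section we set
\[
H:=\lceil N^\delta\rceil,\qquad D:=N^{4\delta},
\]
and we write $\psi(Z):=\theta^{-1}\log\E[Z^\theta]$ for a positive variable $Z$.

\subsection{Interpolation between the two models}

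We place both models in $\R^2$, with one slab per unit of time. For a model with slab length $m$, let $[x]_j$ be the point of $\Z^2$ closest to $\frac{\sqrt m}2x+\frac{jm}2(1,1)$. For integers $i<j$, define
\[
W_{i,j}(x,y):=\frac m4\,\bE\Big[\prod_t\xi_{t,S_t}\,;\,S_{jm}=[y]_j\ \Big|\ S_{im}=[x]_i\Big],
\]
where the product is over $t\in(im,jm]\cap(K_0m,Km]$. These kernels satisfy the Chapman--Kolmogorov relation with respect to Lebesgue measure, and $P_{i,j}:=\E W_{i,j}$ is a Markov kernel. Where $P_{i,j}>0$, the ratio $\overline W_{i,j}:=W_{i,j}/P_{i,j}$ is the partition function of a random walk bridge. By \eqref{llt}, for $t=j-i\in\{1,H\}$,
\begin{equation}\label{mean}
P_{i,j}(x,y)=g_t(y-x)\big(1+O(N^{-1/3})\big)\qquad\text{if }|y-x|\le D\sqrt t.
\end{equation}

We take independent environments for $A$ and $B$. For $0\le k\le K$, with $x_0=0$, let
\[
Z_k:=\int\prod_{j=1}^kW^B_{j-1,j}(x_{j-1},x_j)\prod_{j=k+1}^{K+H}W^A_{j-1,j}(x_{j-1},x_j)\dd x_1\cdots\dd x_{K+H}.
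\]
Then $\psi(Z_0)=\psi^A(\theta)$ and $\psi(Z_K)=\psi^B(\theta)$. As $K\le N^{6\delta}$, it is enough to prove that, uniformly in $1\le k\le K$,
\begin{equation}\label{onestep}
\psi(Z_{k-1})-\psi(Z_k)\ \begin{cases}\le N^{-8\delta+o(1)}&\text{if }\theta\le1,\\ \ge-N^{-8\delta+o(1)}&\text{if }\theta\ge1.\end{cases}
\end{equation}
The proof rests on two lemmas, whose proofs are given at the end of the section.

We call a family of positive variables $V$ \emph{tame} if $\E[V^q]\le N^{o(1)}$ for every fixed $q\in\R$, uniformly over the family. By the inequalities of H\"older and Jensen, products, powers, conditional expectations and averages with deterministic weights of tame variables are tame. A tame variable also satisfies $\E[V]\ge1/\E[V^{-1}]\ge N^{-o(1)}$.

For a law $Q$ on paths of length $n$, let $Z_Q:=Q[\prod_{t=1}^n\xi_{t,S_t}]$. We say that the bridge $\bP(\,\cdot\mid S_n=z)$ is \emph{moderate} if $n\ge N^{1/2}$ and $|2z-(n,n)|\le n^{1/2+1/50}$.

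\begin{lemma}\label{lem:moments}
Let $n\le N^{1-\delta}$.
\begin{itemize}
\item[(i)] For two independent walks with arbitrary starting points, and for $0\le s\le(1+\delta/2)\sigma^2$, we have $\bE^{\otimes2}[(1+s)^{L_n}]\le C$.
\item[(ii)] If $Q$ is the law of the walk or of a moderate bridge of length $n$, then $Q^{\otimes2}[(1+\tilde\sigma^2)^{L_n}]\le C$, and the variables $Z_Q$ are tame.
\end{itemize}
\end{lemma}

In particular, in both models, $\overline W_{i,j}(x,y)$ is tame in the range \eqref{mean}. Switching off part of the disorder amounts to taking a conditional expectation, so it does not affect this.

The second lemma concerns a single slab. Let $e=(x,y)$ and $e'=(x',y')$ satisfy $|y-x|\le D$ and $|y'-x'|\le D$, and put $u:=x-x'$ and $v:=y-y'$. Consider two independent lattice bridges of length $m_\star$, with the endpoints corresponding to $e$ and $e'$. Let $\Gamma^\star(e,e')$ and $\tilde\Gamma^\star(e,e')$ be the expectations of
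\[
(1+\sigma_\star^2)^{L_{m_\star}}-1\qquad\text{and}\qquad(1+\tilde\sigma_\star^2)^{L_{m_\star}}-1 .
\]
If the slab carries disorder, $\Gamma^\star(e,e')$ is the covariance of $\overline W{}^\star(e)$ and $\overline W{}^\star(e')$. We say that $e$ and $e'$ are \emph{close} if $\min(|u|,|v|)<1/D$, and we define
\[
\sk(e,e'):=\ind_{\{e,e'\text{ not close}\}}\int_0^1\frac{g_{2s}(u)\,g_{2(1-s)}(v)}{g_2(u-v)}\dd s .
\]

\begin{lemma}\label{lem:cov}
We always have $0\le\Gamma^\star\le\tilde\Gamma^\star\le C$. If $e$ and $e'$ are not close and $\Lambda\ge0$, then
\[
\tilde\Gamma^\star\le\sk+N^{-1/4},\qquad \Gamma^A-\Gamma^B\ge\frac{\Lambda}{(\log N)^2}\,\sk-N^{-1/4}.
\]
\end{lemma}

\subsection{Removing large displacements}

Fix $k$, and write $x=x_{k-1}$ and $y=x_k$. If $k\le K_0$, let $\cG:=\{|y-x|\le D\}$. If $k>K_0$, write also $w=x_{k-1-H}$ and $z=x_{k+H}$, and let
\[
\cG:=\big\{|y-x|\le D,\ |x-w|\le D\sqrt H,\ |z-y|\le D\sqrt H,\ |z-w|\le D\sqrt{2H+1}\big\}.
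\]
Let $Z$ be $Z_{k-1}$ or $Z_k$, and let $Z'$ be the same integral restricted to $\cG$. We claim that
\begin{equation}\label{trunc}
|\psi(Z)-\psi(Z')|\le e^{-cD^2}.
\end{equation}

First, $\E[Z-Z']\le Ce^{-cD^2}$ by \eqref{llt}. Next, for every fixed $q\in\R$,
\begin{equation}\label{apriori}
N^{-CK}\le\E[Z^q],\ \E[(Z')^q]\le N^{CK}.
\end{equation}
For the upper bound with $q\ge1$, we integrate the slabs one after the other. By Jensen's inequality, each contributes at most the $q$-th moment of a point-to-plane partition function, which is at most $N$ by Lemma~\ref{lem:moments}. For $q<0$, we restrict the integral further to the event that $|x_j-x_{j-1}|\le1$ for all $j$. This event is contained in $\cG$, and it has probability at least $c^{K}$ under the mean kernels. What remains is this probability times an average of products of $K+H$ independent tame variables, and we use Jensen's inequality again. The remaining bounds in \eqref{apriori} follow from these two.

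Finally, since $\log(1+s)\le\sqrt s$,
\[
|Z^\theta-(Z')^\theta|\le|\theta|\,\big(Z^\theta+(Z')^\theta\big)\sqrt{(Z-Z')/Z'} .
\]
The Cauchy--Schwarz inequality and \eqref{apriori} give
\[
\big|\E[Z^\theta]/\E[(Z')^\theta]-1\big|\le|\theta|N^{CK}e^{-cD^2}.
\]
This proves \eqref{trunc}, because $D^2=N^{8\delta}\gg K\log N$.

If $k\le K_0$, the $k$-th slab carries no disorder. Then \eqref{mean} shows that $Z'_{k-1}/Z'_k=1+O(N^{-1/3})$, and \eqref{onestep} follows. From now on $k>K_0$.

\subsection{Exchanging one slab}

Let $\mu_-(w)$ be the contribution of the first $k-1-H$ slabs, and $\mu_+(z)$ that of the slabs after time $k+H$. Write
\[
\overline W{}^-:=\overline W{}^B_{k-1-H,k-1}(w,x),\qquad \overline W{}^\star:=\overline W{}^\star_{k-1,k}(x,y),\qquad \overline W{}^+:=\overline W{}^A_{k,k+H}(y,z).
\]
These three fields and the pair $(\mu_-,\mu_+)$ are independent. Let $\cZ_0$ be the total mass of the measure
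\[
\ind_{\cG}\,\mu_-(w)\,g_H(x-w)\,g_1(y-x)\,g_H(z-y)\,\mu_+(z)\dd w\dd x\dd y\dd z,
\]
and let $\Pi$ be this measure normalized to a probability. By \eqref{mean}, $Z'_{k-1}$ and $Z'_k$ are equal, up to factors $1+O(N^{-1/3})$, to $\cZ^A$ and $\cZ^B$ respectively, where
\[
\cZ^\star:=\cZ_0\int\overline W{}^-\,\overline W{}^\star\,\overline W{}^+\dd\Pi .
\]
It is thus enough to prove \eqref{onestep} for $\psi(\cZ^A)-\psi(\cZ^B)$.

We condition on $(\mu_-,\mu_+)$ until further notice; all bounds will be uniform in this pair. Let $\bar\nu$ be the law of $e=(x,y)$ under $\Pi$, and set
\[
a(e):=\Pi\big[\overline W{}^-\overline W{}^+\,\big|\,e\big],\qquad \zeta:=\int a\dd\bar\nu,\qquad \dd\nu:=\frac a\zeta\dd\bar\nu,\qquad X^\star:=\int\overline W{}^\star\dd\nu .
\]
Then $\cZ^\star=\cZ_0\,\zeta X^\star$. The variables $a(e)$ and $\zeta$ are tame. Conditionally on $\overline W{}^\pm$, the variable $X^\star$ is tame and has mean one.

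\subsubsection*{The overlap}
Define
\[
I:=\iint\sk\dd\nu\dd\nu,\qquad \cN:=\nu^{\otimes2}(e,e'\text{ are close}),
\]
and let $\bar I,\bar\cN$ be the same quantities for $\bar\nu$. We claim that
\begin{equation}\label{smalloverlap}
\bar I\le C/H,\qquad \bar\cN\le C/D^2 .
\end{equation}
Indeed, given $(w,z)$, the law of $(x,y)$ under $\Pi$ is that of a Brownian bridge of duration $2H+1$, observed at times $H$ and $H+1$, and conditioned on the first three constraints in $\cG$. By the fourth constraint, the mean of each of the three displacements is at most $1/\sqrt2$ times its threshold. So the conditioning event has probability at least $1/2$.

It follows that $x$ and $y$ have densities bounded by $C/H$ under $\bar\nu$, which gives the bound on $\bar\cN$. More generally, let $h_s^e$ be the density at time $s$ of the Brownian bridge of duration one from $x$ to $y$. Then $h_s:=\int h^e_s\,\bar\nu(\mathrm de)$ is a probability density bounded by $C/H$. The integrand in the definition of $\sk$ equals $\int h_s^eh_s^{e'}$. Hence $\bar I\le\int_0^1\|h_s\|_2^2\dd s\le C/H$, and \eqref{smalloverlap} is proved.

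For any fixed $r\ge1$, the variables $\zeta^{\theta/r-2}a(e)a(e')$ are tame. Fubini's theorem and Minkowski's inequality therefore give
\begin{equation}\label{overlap}
\E[\zeta^\theta I]\ge N^{-o(1)}\bar I,\qquad \E[\zeta^\theta I^r]\le N^{o(1)}\bar I^{\,r},\qquad \E[\zeta^\theta\cN]\le N^{o(1)}\bar\cN .
\end{equation}

\subsubsection*{The second-order expansion}
Let $\E_0$ denote the expectation over the $k$-th slab only, and set
\[
V^\star:=\E_0[(X^\star-1)^2]=\iint\Gamma^\star\dd\nu\dd\nu,\qquad \tilde V^\star:=\iint\tilde\Gamma^\star\dd\nu\dd\nu .
\]
We use the following inequality \cite[Prop.~2.1]{R}: if $\tau\ge2$ and $\E[Y'\mid Y]=0$, then $\|Y+Y'\|_\tau^2\le\|Y\|_\tau^2+(\tau-1)\|Y'\|_\tau^2$. By induction on the number of variables, it implies that every multilinear polynomial in the $\xi_i-1$ satisfies
\[
\Big\|\sum_{\cM}c_{\cM}\prod_{i\in\cM}(\xi_i-1)\Big\|_\tau^2\le\sum_{\cM}c_{\cM}^2\big((\tau-1)\|\xi-1\|_\tau^2\big)^{|\cM|}.
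\]
As $\beta\to0$ we have $\|\xi-1\|_\tau/\sigma\to\|\omega\|_\tau$, and $\|\omega\|_\tau\to1$ as $\tau\downarrow2$. We can thus fix $\tau\in(2,3]$ such that $(\tau-1)\|\xi-1\|_\tau^2\le\tilde\sigma^2$ in both models, for $\beta$ small. Expanding $X^\star-1$ in the variables $\xi_i-1$, we obtain
\begin{equation}\label{hyper}
\E_0\big[|X^\star-1|^\tau\big]^{2/\tau}\le\tilde V^\star .
\end{equation}
We now choose
\[
r:=\frac{\tau+2}4\in\Big(1,\frac\tau2\Big),\qquad \eta:=\frac{\delta(r-1)}2\le\frac\delta8 .
\]

Let $\phi(s):=\int_1^s(s-s')(s')^{\theta-2}\dd s'$, so that
\begin{equation}\label{taylor}
\frac{s^\theta-1}{\theta}=(s-1)+(\theta-1)\phi(s).
\end{equation}
Uniformly in $|\theta|\le\bar\theta$ and $s>0$,
\[
\Big|\phi(s)-\frac{(s-1)^2}2\Big|\le C\min(1,|s-1|)^{2r}\big(s^{\bar\theta+2}+s^{-\bar\theta-2}\big).
\]
H\"older's inequality with exponent $\tau/(2r)>1$, the tameness of $X^\star$, and \eqref{hyper} yield
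\[
\big|\E_0[\phi(X^\star)]-\tfrac12V^\star\big|\le N^{o(1)}(\tilde V^\star)^r .
\]
By Lemma~\ref{lem:cov} and the assumption $\Lambda\ge N^{-\eta}$,
\[
V^A-V^B\ge N^{-\eta-o(1)}I-C\cN-N^{-1/4},\qquad (\tilde V^\star)^r\le C\big(I^r+\cN+N^{-1/4}\big).
\]
We multiply by $\zeta^\theta$, take the expectation, and use \eqref{overlap}. This gives
\[
\E\big[\zeta^\theta\big(\phi(X^A)-\phi(X^B)\big)\big]\ge N^{-\eta-o(1)}\bar I-N^{o(1)}\big(\bar I^{\,r}+\bar\cN+N^{-1/4}\big).
\]
By \eqref{smalloverlap} we have $\bar I^{\,r}\le CN^{-2\eta}\bar I$, so the term $\bar I^{\,r}$ is absorbed by the first one. Hence
\begin{equation}\label{sign}
\E\big[\zeta^\theta\big(\phi(X^A)-\phi(X^B)\big)\big]\ge-N^{-8\delta+o(1)}.
\end{equation}

\subsubsection*{Conclusion}
We now integrate over $(\mu_-,\mu_+)$. By \eqref{taylor} and $\E_0[X^\star]=1$,
\[
\frac{\E[(\cZ^A)^\theta]-\E[(\cZ^B)^\theta]}\theta=(\theta-1)\,\E\big[\cZ_0^\theta\zeta^\theta\big(\phi(X^A)-\phi(X^B)\big)\big].
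\]
By \eqref{sign}, the right-hand side is at most $N^{-8\delta+o(1)}\E[\cZ_0^\theta]$ if $\theta\le1$, and at least $-N^{-8\delta+o(1)}\E[\cZ_0^\theta]$ if $\theta\ge1$. Moreover $\E[(\cZ^\star)^\theta]\ge N^{-o(1)}\E[\cZ_0^\theta]$, because $\zeta X^\star$ is tame given $(\mu_-,\mu_+)$. The inequality $\log(s/s')\le(s-s')/s'$ now gives \eqref{onestep}, and Proposition~\ref{prop:key} is proved. \qed

\subsection{Proof of Lemma \ref{lem:moments}}

We use a crude version of the collision expansion of \cite{CSZ19,CZ,LZ}, where sharper results are obtained for free walks. For $h\ge2$ walks and $s>0$, let
\[
F_h(s):=\prod_{t=0}^n\prod_{1\le i<j\le h}\big(1+s\ind_{\{S^i_t=S^j_t\}}\big).
\]
For $2\le l\le h$ we have $\log\E[\xi^l]\sim\binom l2\beta^2$. Hence, for $\beta$ small,
\begin{equation}\label{replica}
\E[Z_Q^h]\le Q^{\otimes h}[F_h(\tilde\sigma^2)].
\end{equation}
Expanding the product, $F_h(s)$ is the sum of $s^{|\cM|}$ over the sets $\cM$ of \emph{marks} $(t,\{i,j\})$ that are realized, meaning that $S^i_t=S^j_t$ for each mark in $\cM$.

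\subsubsection*{Free walks}
Let $\bP_{\mathbf a}$ be the law of the walk whose increments have independent Bernoulli coordinates with mean $\mathbf a$, where $|\mathbf a-(\frac12,\frac12)|\le N^{-1/5}$. The local limit theorem is uniform in $\mathbf a$. For $s\le(1+\delta/2)\sigma^2$, it gives
\begin{equation}\label{subcrit}
\sup_z\bP_{\mathbf a}(S_t=z)\le\frac C{1+t},\qquad s\sum_{t=1}^n\bP_{\mathbf a}^{\otimes2}(S_t=S'_t)\le1-\frac\delta3 .
\end{equation}
Here we used that $\sigma^2\log n\le\pi(1-\delta)$. We claim that, for such $s$ and for arbitrary starting points,
\begin{equation}\label{free}
\bE_{\mathbf a}^{\otimes2}[F_2(s)]\le C,\qquad \bE_{\mathbf a}^{\otimes h}[F_h(s)]\le N^{o(1)}.
\end{equation}

Order the marks of $\cM$ by time, breaking ties by a fixed order on pairs. Group consecutive marks carrying the same pair into maximal \emph{runs}. Let $t_l\le t'_l$ be the first and last times of the $l$-th run, with $t'_0=t'_{-1}=0$. Set $d_l:=t_l-t'_{l-1}$ for $l\ge1$, and $d_0:=0$.

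For $l\ge2$, one of the two walks in run $l$ does not belong to run $l-1$. The earlier marks put no constraint on this walk after time $t'_{l-2}$. Condition on its path up to that time and on all the other walks. We see that, given that the earlier marks are realized, the first mark of run $l$ is realized with probability at most
\[
\frac{C}{1+t_l-t'_{l-2}}\le\frac C{1+d_l+d_{l-1}} .
\]
The same bound holds for $l=1$. By the Markov property and \eqref{subcrit}, the sum over the other marks of a run contributes a factor at most $3/\delta$.

If $h=2$ there is at most one run. The total is then at most $1+C\sigma^2\log(n+2)\le C$, which proves (i). In general,
\[
\bE_{\mathbf a}^{\otimes h}[F_h(s)]\le1+\sum_{k\ge1}(C\sigma^2)^k\sum_{0\le d_1,\dots,d_k\le n}\ \prod_{l=1}^k\frac1{1+d_l+d_{l-1}} .
\]
For $\kappa\in(0,1)$ we have $\sum_{d'\ge0}(1+d')^{-\kappa}(1+d+d')^{-1}\le C_\kappa(1+d)^{-\kappa}$. We insert the factor $(1+n)^\kappa(1+d_k)^{-\kappa}\ge1$ and sum over $d_k,\dots,d_1$ in this order. The inner sum is at most $(1+n)^\kappa C_\kappa^k$. Since $\sigma\to0$ and $\kappa$ is arbitrary, \eqref{free} follows.

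\subsubsection*{Bridges}
Let $Q$ be a moderate bridge ending at $z$, and take $\mathbf a=z/n$. Then $Q=\bP_{\mathbf a}(\,\cdot\mid S_n=z)$, and $\bP_{\mathbf a}(S_n=z)\ge c/n$ by Stirling's formula.

The times of the marks of $\cM$ cut $[0,n]$ into at most $|\cM|+1$ intervals. Choose a longest one, and condition on the increments of the $h$ walks outside it. By \eqref{subcrit}, all the walks end at $z$ with conditional probability at most $(C(|\cM|+1)/n)^h$. On this event, the marks before the interval are collisions of the forward walks, and those after it are collisions of the reversed walks $(S^i_n-S^i_{n-t})_t$. These two sets of constraints involve disjoint sets of increments. Since $(|\cM|+1)^h\le C(1+\delta/8)^{|\cM|}$ and $(1+\delta/8)(1+\delta/4)\le1+\delta/2$, we obtain
\[
Q^{\otimes h}[F_h(\tilde\sigma^2)]\le C\,\bE_{\mathbf a}^{\otimes h}\big[F_h\big((1+\delta/2)\sigma^2\big)\big]^2 .
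\]
Together with \eqref{replica} and \eqref{free}, this proves the first bound in (ii) and controls the positive moments of $Z_Q$. The negative moments are bounded by Lemma~\ref{lem:conc} below, applied with $\cK\le C$. \qed

\subsection{Proof of Lemma \ref{lem:cov}}

Fix one of the two models, and let $s\in\{\sigma^2,\tilde\sigma^2\}$. Write $\Gamma_s$ for the corresponding quantity, $\Gamma$ or $\tilde\Gamma$. Let $Q_e(\cM)$ be the probability that the bridge associated with $e$ visits all the points of a space-time set $\cM$. Then
\[
1+\Gamma_s(e,e')=\sum_{\cM}s^{|\cM|}Q_e(\cM)Q_{e'}(\cM).
\]
So $\Gamma_s\le C$ by the Cauchy--Schwarz inequality and Lemma~\ref{lem:moments}(ii). From now on we assume that $|u|,|v|\ge1/D$. Note also that $|u-v|\le2D$.

\subsubsection*{Step 1: reduction to the difference of the walks}
Consider two free walks with the prescribed starting points. Let $Y:=S-S'$ and $\Sigma:=(S_m-S_0)+(S'_m-S'_0)-(m,m)$. Prescribing both endpoints amounts to prescribing $Y_m=\hat v$ and $\Sigma=\hat w$, where $|\hat w|\le CD\sqrt m$. With $\hat u:=Y_0$, we have
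\[
2\hat u/\sqrt m=u+O(m^{-1/2}),\qquad 2\hat v/\sqrt m=v+O(m^{-1/2}).
\]
Let $J_i$ be the number of steps at which the $i$-th coordinate of $Y$ does not move. Given $Y$, the two coordinates of $\Sigma$ are independent sums of $J_1$ and $J_2$ independent signs. On $\{Y_m=\hat v\}$, the number $J_i$ has the parity of $\hat w_i$. If moreover $|J_i-m/2|\le m^{3/5}$ for $i=1,2$, Stirling's formula gives
\[
\bP^{\otimes2}(\Sigma=\hat w\mid Y)=\frac4{\pi m}e^{-|\hat w|^2/m}\big(1+O(N^{-1/3})\big).
\]
The condition on $J_1,J_2$ fails with probability at most $4e^{-2m^{1/5}}$. By Lemma~\ref{lem:moments}(i), the variable $(1+s)^{L_m}$ has a bounded moment of order $1+\delta/8$. So its expectation on this exceptional event is at most $Ce^{-cm^{1/5}}$. This is negligible, since the prescribed endpoints have probability at least $e^{-CD^2}$. As $L_m$ is a function of $Y$, we conclude that
\[
1+\Gamma_s=\big(1+O(N^{-1/3})\big)\,\bE^{\otimes2}\big[(1+s)^{L_m}\,\big|\,Y_m=\hat v\big].
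\]
Define $U_s(0):=s$ and $U_s(l):=s\sum_{i=1}^l\bar p_i(0)U_s(l-i)$ for $l\ge1$. We expand $(1+s)^{L_m}$ and sum according to the first and last marks. Using $\Gamma_s\le C$, we get
\begin{equation}\label{gamma1}
\Gamma_s=\sum_{l=0}^mU_s(l)\sum_{i=1}^{m-l}\frac{\bar p_i(\hat u)\,\bar p_{m-l-i}(\hat v)}{\bar p_m(\hat u-\hat v)}+O(N^{-1/3}).
\end{equation}
We record two bounds on $U_s$:
\begin{equation}\label{U}
\sum_{l=0}^mU_s(l)\le C\sigma^2,\qquad l\,U_s(l)\le C\sigma^4\quad\text{for }l\le m.
\end{equation}
The first follows from \eqref{subcrit}. For the second, differentiating generating functions shows that $(lU_s(l))_l$ is the convolution of $U_s*U_s$ with the bounded sequence $(i\bar p_i(0))_i$.

\subsubsection*{Step 2: Gaussian approximation}
For $t,t'>0$ with $t+t'\le1$, set
\[
G(t,t'):=\frac{g_{2t}(u)g_{2t'}(v)}{g_2(u-v)}=\frac{e^{-E}}{4\pi tt'},\qquad E:=\frac{|u|^2}{4t}+\frac{|v|^2}{4t'}-\frac{|u-v|^2}4\ge0,
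\]
and set $G=0$ if $tt'=0$. We have $|u|^2/4t\le E+D^2$, hence $1/t\le4D^2(E+D^2)$, and the same holds for $v$ and $t'$. It follows that $G\le CD^8$ and $|\nabla G|\le CD^{14}\le N^{1/100}$. Define
\[
\Phi(t):=\int_0^{1-t}G(t',1-t-t')\dd t'\ \text{ for }t\le1,\qquad \Phi(t):=0\ \text{ for }t\ge1.
\]
Then $\Phi$ is Lipschitz with constant $CN^{1/100}$, and $\Phi(0)=\sk(e,e')$.

For $0\le i\le m$ we have, with the convention $g_0(u)=0$,
\[
\frac m4\bar p_i(\hat u)=g_{2i/m}(u)\big(1+O(N^{-2/5})\big)+O\big(e^{-N^{1/100}}\big).
\]
Indeed, if $|u|\sqrt{m/i}\le N^{1/100}$, then $i\ge N^{0.97}$ and we use the first estimate in \eqref{llt}. Otherwise both terms are $O(e^{-N^{1/100}})$, by the second estimate in \eqref{llt}. The same approximation holds for $\hat v$. Also $\frac m4\bar p_m(\hat u-\hat v)=g_2(u-v)(1+O(N^{-2/5}))$, and $g_2(u-v)\ge ce^{-D^2}$. The inner sum in \eqref{gamma1} is therefore a Riemann sum for $4\Phi(l/m)$, up to an error $O(N^{-1/3})$. This gives
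\begin{equation}\label{gamma2}
\Gamma_s=4\sum_{l=0}^mU_s(l)\,\Phi(l/m)+O(N^{-1/3}).
\end{equation}

Since $g_{bt}\le g_t/b$ for $b\le1$, a change of variables shows that $\Phi(t)\le\Phi(0)/(1-t)$ for $t<1$. We split the sum in \eqref{gamma2} at $l=m/2$ and use \eqref{U}. The sum is at most $C(\sigma^2+\sigma^4\log m)\Phi(0)=o(1)\,\Phi(0)$. This proves the bound on $\tilde\Gamma^\star$.

\subsubsection*{Step 3: comparison of the two renewal functions}
Consider the following locally finite measures on $[0,\infty)$:
\[
\mathsf U^\star:=\sum_{l\ge0}U_{\sigma_\star^2}(l)\,\boldsymbol\delta_{l/m_\star},\qquad
\mathsf M^\star:=\sigma_\star^{-2}\boldsymbol\delta_0-\sum_{i\ge1}\bar p_i(0)\,\boldsymbol\delta_{i/m_\star}.
\]
The definition of $U_s$ says that $\mathsf M^\star*\mathsf U^\star=\boldsymbol\delta_0$. Hence
\[
\mathsf U^A-\mathsf U^B=\mathsf U^A*\mathsf U^B*\Xi,\qquad\text{where }\Xi:=\mathsf M^B-\mathsf M^A .
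\]
By \eqref{Rn} and the relation $\sigma_\star^{-2}=\frac1\pi\log N_\star$,
\[
\Xi([0,t])=\sigma_B^{-2}-\sigma_A^{-2}+R_{\lfloor tm_A\rfloor}-R_{\lfloor tm_B\rfloor}=\frac\Lambda\pi+O\Big(\frac1{1+tm_A}\Big).
\]
An integration by parts gives, uniformly in $t\ge0$,
\[
\int\Phi(t+t')\,\Xi(\mathrm dt')=-\int_0^1\Phi'(t+t')\,\Xi([0,t'])\dd t'=\frac\Lambda\pi\Phi(t)+O(N^{-1/2}).
\]
On $[0,1]$, the positive measure $\mathsf U^A*\mathsf U^B$ has mass at most $1$ by \eqref{U}, and it has an atom of size $\sigma_A^2\sigma_B^2$ at the origin. Since $\Phi\ge0$, \eqref{gamma2} yields
\[
\Gamma^A-\Gamma^B\ge\frac{4\Lambda}\pi\,\sigma_A^2\sigma_B^2\,\Phi(0)-O(N^{-1/3}).
\]
This concludes the proof, as $\sigma_A^2\sigma_B^2\sim\pi^2/(\log N)^2$. \qed

\section{Concentration and finite-volume estimates}\label{sec:conc}

\subsection{Concentration of $\log Z_Q$}

Bounding the lower tail of a partition function through the overlap is a classical idea, see \cite{CH,BL,CSZ20}. For Gaussian environments, sharp bounds are given in \cite{LX}. We need a version that holds under \eqref{hyp} alone. It combines Marton's coupling, used as in \cite{M,S}, with the entropy method.

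\begin{lemma}\label{lem:conc}
There exist $C,\theta_0>0$ such that the following holds for every $q>0$, when $\beta$ is small enough depending on $q$. Let $Q$ be a law on a finite set of paths of length $n$, and let $\cK:=\log Q^{\otimes2}[(1+\tilde\sigma^2)^{L_n}]$. Then
\[
-\E\log Z_Q\le C\cK,\qquad \Big|\frac1\theta\log\E[Z_Q^\theta]-\E\log Z_Q\Big|\le C|\theta|\cK\quad\text{for }\theta\in[-q,\theta_0]\setminus\{0\}.
\]
\end{lemma}

\begin{proof}
Write $Z=Z_Q$, and index by $i$ the finitely many space-time sites involved. Let $\rho_i$ be the probability that the path visits $i$ under the polymer measure, and let $\cI:=\sigma^2\sum_i\rho_i^2$. Let $Z_i^0$ and $\rho_i^0$ be the values of $Z$ and $\rho_i$ when $\xi_i$ is replaced by $1$. Then $Z=Z_i^0V_i$ with $V_i:=1+\rho_i^0(\xi_i-1)$, and
\begin{equation}\label{onesite}
V_i\ge\min(1,\xi_i),\qquad \min(1,\xi_i)\le\rho_i/\rho_i^0\le\max(1,\xi_i).
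\end{equation}
For $\beta$ small we have $\E[\min(1,\xi)^3]\ge\frac12$ and $\E[(\xi-1)^2\min(1,\xi)^{-2}]\le C\sigma^2$.

Let $\kappa:=\delta/8$ and $Y:=Q^{\otimes2}[e^{\kappa\sigma^2L_n}\prod_t\xi_{t,S_t}\xi_{t,S'_t}]$. Under the product of two polymer measures, $\sigma^2L_n$ has mean $\cI$. Jensen's inequality and the bound $(1+\sigma^2)e^{\kappa\sigma^2}\le1+\tilde\sigma^2$ therefore give
\begin{equation}\label{entropic}
\kappa\cI\le\log Y-2\log Z,\qquad \E[Y]\le e^{\cK}.
\end{equation}

\smallskip\noindent\emph{The mean.}
Replace each $\xi_i$ by $1$ with probability $1-s$, independently. Let $h(s)$ be the resulting value of $-\E\log Z$. The bounds \eqref{onesite} and \eqref{entropic} remain valid in this diluted environment. Since $-\log V\le1-V+(V-1)^2/V$, we have, in the diluted environment,
\begin{align*}
h'(s)&=\sum_i\E\big[-\log\big(1+\rho_i^0(\xi_i-1)\big)\big]\\
&\le C\sigma^2\sum_i\E[(\rho_i^0)^2]\le C\,\E[\cI]\le C\big(\cK+h(s)\big).
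\end{align*}
As $h(0)=0$, Gr\"onwall's lemma gives $-\E\log Z\le C\cK$. Then \eqref{entropic} gives
\begin{equation}\label{meanI}
\E[\cI]\le C\cK.
\end{equation}

\smallskip\noindent\emph{Positive $\theta$.}
Let $\E_\theta$ be the expectation under the law with density $Z^\theta/\E[Z^\theta]$, and let $\cH$ be the relative entropy of this law with respect to $\P$. Write $\mathrm{Ent}(V):=\E[V\log V]-\E[V]\log\E[V]$. The subadditivity of entropy \cite[Ch.~4]{BLM} states that $\mathrm{Ent}(Z^\theta)\le\sum_i\E[\mathrm{Ent}_i(Z^\theta)]$, where $\mathrm{Ent}_i$ is taken with respect to $\xi_i$ only.

We have $\mathrm{Ent}(V)\le\E[(V-1)^2]$ and, for $\theta\le1$, $|V_i^\theta-1|\le\theta|V_i-1|/\min(1,\xi_i)$. Hence, by \eqref{onesite},
\[
\mathrm{Ent}(Z^\theta)\le C\theta^2\sigma^2\sum_i\E\big[(Z_i^0)^\theta(\rho_i^0)^2\big]\le C\theta^2\,\E[Z^\theta\cI].
\]
In other words, $\cH\le C\theta^2\E_\theta[\cI]$. On the other hand, $\E_\theta\log Y\le\cH+\log\E[Y]$ and $\E_\theta\log Z\ge\E\log Z$. So \eqref{entropic} gives $\kappa\E_\theta[\cI]\le\cH+C\cK$. If $\theta_0$ is small enough, we conclude that $\cH\le C\theta^2\cK$ for $\theta\le\theta_0$. The derivative of $\theta^{-1}\log\E[Z^\theta]$ equals $\cH/\theta^2$, and the claim follows by integration.

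\smallskip\noindent\emph{Negative $\theta$.}
Let $\theta=-b$ with $0<b\le q$, and keep the notation $\E_\theta$ and $\cH$. Then
\begin{equation}\label{variational}
\log\E[Z^{-b}]=-b\,\E_\theta\log Z-\cH .
\end{equation}
We couple an environment $\omega$ of law $\P$ with an environment $\omega'$ of the tilted law, one site after the other. Let $\mu$ be the one-site law. Let $d_i$ be the density with respect to $\mu$ of the conditional law of $\omega'_i$ given $(\omega'_j)_{j<i}$. Given the previous pairs, we draw $(\omega_i,\omega'_i)$ from a maximal coupling of $\mu$ and $d_i\mu$. With $\cH_i:=\int(d_i\log d_i-d_i+1)\dd\mu$, the chain rule gives $\sum_i\E[\cH_i]=\cH$.

Set $G_i(x):=\beta|x|\min(1,\rho_i^0(\omega)e^{\beta|x|})$. This function increases with $|x|$, and it does not depend on $\omega_i$. Since $\log Z$ is a convex function of the environment, \eqref{onesite} gives
\begin{align*}
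\log Z(\omega)-\log Z(\omega')&\le\sum_i\beta\rho_i(\omega)(\omega_i-\omega'_i)\\
&\le2\sum_i\big(G_i(\omega_i)+G_i(\omega'_i)\big)\ind_{\{\omega_i\ne\omega'_i\}} .
\end{align*}
The variables $(\omega_j)_{j>i}$ are independent of $(\omega_j,\omega'_j)_{j\le i}$. So, given $(\omega_j)_{j\ne i}$ and $(\omega'_j)_{j<i}$, the $i$-th term has expectation $2\int G_i|d_i-1|\dd\mu$. For $y,d\ge0$, Young's inequality gives
\[
y|d-1|\le(d\log d-d+1)+\tfrac12y^2e^y .
\]
Taking $y=2bG_i$, we obtain for $\beta$ small
\begin{align*}
2\int G_i|d_i-1|\dd\mu&\le\frac{\cH_i}b+2b\beta^2(\rho_i^0)^2\int x^2e^{(2+2b)\beta|x|}\,\mu(\mathrm dx)\\
&\le\frac{\cH_i}b+Cb\sigma^2(\rho_i^0)^2 .
\end{align*}
Summing over $i$, and using \eqref{onesite} and \eqref{meanI}, we get $\E\log Z-\E_\theta\log Z\le\cH/b+Cb\cK$. By \eqref{variational},
\[
\log\E[Z^{-b}]\le-b\,\E\log Z+Cb^2\cK .
\]
The converse bound $\log\E[Z^{-b}]\ge-b\,\E\log Z$ is Jensen's inequality.
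\end{proof}

\subsection{Proof of Proposition \ref{prop:fv}}\label{sec:fv}

The first part follows \cite{CV}. Let $\hat Z_n(x)$ be the contribution to $\hat Z_n$ of the paths ending at $x$, and let $M_n:=\sum_x\E[\hat Z_n(x)^p]$. For $p\le1$, the Markov property, together with the concavity and the subadditivity of $s\mapsto s^p$, gives
\[
\E[\hat Z_n^p]\,\E[\hat Z_{n'}^p]\le\E[\hat Z_{n+n'}^p]\le M_n\,\E[\hat Z_{n'}^p].
\]
For $p\ge1$, both inequalities are reversed. So $n\tf_p$ lies between $\log\E[\hat Z_n^p]$ and $\log M_n$. There are $(n+1)^2$ possible endpoints, hence these two numbers differ by at most $2|p-1|\log(n+1)$.

Next, $\hat Z_{a,b}$ is an average of copies of $\hat Z_n$, with weights $\bP(S_a=x)$. For the same reasons as above, $\E[\hat Z_{a,b}^p]$ lies between $\E[\hat Z_n^p]$ and $\E[\hat Z_n^p]\sum_x\bP(S_a=x)^p$. The logarithm of the last sum is at most $2|p-1|\log(a+1)$ in absolute value. This proves \eqref{fv1}.

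Now let $0<\theta\le\theta_0$. Superadditivity, Jensen's inequality and the preceding bounds give
\begin{gather*}
\E\log\hat Z_n\le-n\Delta\tf\le\frac{n\tf_\theta}\theta\le\psi_{0,n}(\theta)+\frac2\theta\log(n+1),\\
\psi_{0,n}(-\theta)\le\psi_{a,b}(-\theta)\le\psi_{a,b}(\theta)\le\psi_{0,n}(\theta)+\frac2\theta\log(a+1).
\end{gather*}
By Lemma~\ref{lem:moments}(i) and the Markov property, applied on intervals of length $\lfloor N^{1-\delta}\rfloor$,
\[
\log\bE^{\otimes2}\big[(1+\tilde\sigma^2)^{L_n}\big]\le C\big(1+n/N^{1-\delta}\big).
\]
Lemma~\ref{lem:conc} then shows that $\psi_{0,n}(\theta)$ and $\psi_{0,n}(-\theta)$ are within $C\theta(1+n/N^{1-\delta})$ of $\E\log\hat Z_n$. This proves \eqref{fv2}. \qed

\end{document}
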